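\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\A}{\mathcal{A}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On the Alexandrov problem in the Heisenberg space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Heisenberg space $\Nil(\tau)$ is the total space of the Killing submersion over $\R^2$ with constant bundle curvature $\tau>0$. We prove that its only compact Alexandrov embedded surfaces with constant mean curvature $H\geq\tau/2$ are the rotational spheres. Nothing is assumed about genus, symmetry or stability. The proof rests on a sharp integral inequality, which also holds in quotients of $\Nil(\tau)$, and which is obtained by eroding the enclosed region along an explicit time-dependent anisotropic flow.
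\end{abstract}

\maketitle

\section{Introduction}

Among the Killing submersions with simply connected total space, the homogeneous ones are the $\E(\kappa,\tau)$-spaces, as shown by Manzano~\cite{Man}. One of the main reasons to study them is the theory of surfaces with constant mean curvature $H$, or \emph{$H$-surfaces}, and one of the main questions of that theory is the \emph{Alexandrov problem}: to determine the compact embedded $H$-surfaces. In $\R^3$ they are round spheres~\cite{Ale}, and in $\mathbb H^2\times\R$ they are rotational spheres~\cite{HH}. Both results follow from the reflection method. When $\tau\neq0$ and $\kappa\neq4\tau^2$, all isometries of $\E(\kappa,\tau)$ preserve orientation, and this method is not available.

The basic case is the Heisenberg space $\Nil(\tau)=\E(0,\tau)$, $\tau>0$. It contains an embedded rotational $H$-sphere for each $H>0$, see~\cite{Tom,FMP}. It is conjectured that there are no other compact embedded $H$-surfaces, and Fern\'andez and Mira~\cite[Section 4]{FM} list this among the major unsolved problems of the subject. Abresch and Rosenberg~\cite{AR} settled the case of genus zero. Recently, Espinar and Mira~\cite{EM} proved that closed weakly stable $H$-surfaces are rotational spheres, thereby solving the isoperimetric problem. In the sub-Riemannian Heisenberg group, the compact $\mathcal C^2$ examples were classified by Ritor\'e and Rosales~\cite{RR}. On the other hand, Liu and Ma~\cite{LM} have disproved the analogous conjecture in hemispheres of the Berger spheres with $\kappa>8\tau^2$.

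A compact connected immersed surface $\Sigma$ is \emph{Alexandrov embedded} if the immersion extends to a compact $3$-manifold $\Omega$ with $\partial\Omega=\Sigma$. Its mean curvature is computed with respect to the inner normal.

\begin{theorem}\label{thm:main}
A compact connected Alexandrov embedded $H$-surface in $\Nil(\tau)$ with $H\geq\tau/2$ is a rotational sphere. In particular, this holds for embedded surfaces.
\end{theorem}

In the standard normalization $\tau=\frac12$, the condition reads $H\geq\frac14$. The conjecture is not proved here for $0<H<\tau/2$. The bound on $H$ is essential only in Proposition~\ref{prop:monotone}, and Remark~\ref{rmk:limit} shows that this step does fail when $H/\tau$ is small.

Let $\xi$ be the unit vertical Killing field, $N$ the outer unit normal, and $\nu=\langle N,\xi\rangle$ the angle function. The dilations of $\Nil(\tau)$ give the Minkowski formula $\int_\Sigma(3-\nu^2)=8H\operatorname{Vol}(\Omega)$, see Lemma~\ref{lem:mink}. Hence Theorem~\ref{thm:main} is the case $\Gamma=\{1\}$ of the next result.

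\begin{theorem}\label{thm:ineq}
Let $\Gamma$ be a discrete subgroup of $\Nil(\tau)$, and let $\Omega$ be a compact connected $3$-manifold immersed in $\Gamma\backslash\Nil(\tau)$. Suppose that $\Sigma=\partial\Omega$ is a connected $H$-surface with $H\geq\tau/2$ and $\nu\not\equiv0$. Then either $\Sigma$ is a rotational sphere or
\begin{equation}\label{eq:ineq}
\int_\Sigma(3-\nu^2)>8H\operatorname{Vol}(\Omega).
\end{equation}
\end{theorem}

Playing a Minkowski formula against an inequality of Heintze--Karcher type is the strategy of Ros~\cite{Ros} and of Montiel and Ros~\cite{MR}. It was adapted to anisotropic functionals in~\cite{HLMG}, and Brendle~\cite{Bre} recast it as a monotonicity along a normal flow. In $\Nil(\tau)$ the inequality has to be sharp on a sphere that is not umbilical, and it has to produce exactly the weight $3-\nu^2$. We will achieve this by letting the speed of the flow depend on both time and angle, and by attaching to it a vector field $W$ on $\Omega$ with three properties:
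\begin{itemize}
\item the flux of $W$ through $\Sigma$ has density $3-\nu^2$;
\item $\dv W\geq8H$ wherever the flow is smooth, the difference being a multiple of the squared norm of the Abresch--Rosenberg differential;
\item the jumps of $W$ across the cut locus have the favourable sign.
\end{itemize}
Section~\ref{sec:basic} contains the preliminaries. The field is defined in Section~\ref{sec:field}, where the inequality behind the third property is proved. Its divergence is computed in Section~\ref{sec:curves}, and the proof is completed in Section~\ref{sec:uniqueness}.

\section{Surfaces in the Heisenberg space}\label{sec:basic}

\subsection{The Killing submersion}
We use the model $\Nil(\tau)=\C\times\R$, with product $(\zeta,z)(\zeta',z')=(\zeta+\zeta',z+z'+\tau\im(\bar\zeta\zeta'))$ and left-invariant metric
\[|d\zeta|^2+\theta^2,\qquad\theta=dz-\tau\im(\bar\zeta\,d\zeta).\]
The Killing submersion is $(\zeta,z)\mapsto\zeta$, and $\xi=\partial_z$. If $\A=\frac12\im(d\bar\zeta\wedge d\zeta)$ is the area form of the base, then $d\theta=-2\tau\A$ and $\vol=\A\wedge\theta$.

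A tangent vector $X$ will be written as $(d\zeta(X),\theta(X))\in\C\times\R$, which identifies all tangent spaces. The right-invariant field with value $(b,c)$ at the identity is $(b,c-2\tau\im(\bar\zeta b))$. Therefore, the products of a vector $(w,\nu)$ at $(\zeta,z)$ with the right-invariant fields determine, and are determined by,
\begin{equation}\label{eq:momentum}
\nu\qquad\text{and}\qquad w-2i\tau\nu\zeta.
\end{equation}

Let $\Sigma$ be an $H$-surface oriented by the unit normal $N=(N_h,\nu)$, where $AX=\overline\nabla_XN$ has trace $2H$. Then $\A=\nu\,dA$ on $\Sigma$. Where $\nu\neq0$, define real $1$-forms $\gamma_0,\alpha_0$ by $\overline{N_h}\,d\zeta=\nu\gamma_0+i\alpha_0$. Orthogonality to $N$ gives $\gamma_0=-\theta$. Moreover, $d\alpha_0$ is the planar divergence of $N_h$ times $\A$. Hence
\begin{equation}\label{eq:structure}
d\gamma_0=2\tau\A,\qquad d\alpha_0=2H\A.
\end{equation}

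\begin{lemma}\label{lem:mink}
If $\Omega$ is compact and immersed in $\Nil(\tau)$, and $\partial\Omega$ is an $H$-surface, then $\int_{\partial\Omega}(3-\nu^2)=8H\operatorname{Vol}(\Omega)$.
\end{lemma}

\begin{proof}
Let $X$ generate the dilations $(\zeta,z)\mapsto(e^r\zeta,e^{2r}z)$. The Lie derivative of the metric along $X$ is $2|d\zeta|^2+4\theta^2$. Thus $\dv X=4$, and the tangential divergence of $X$ is $4-|N_h|^2-2\nu^2=3-\nu^2$. The latter integrates to $2H\int_{\partial\Omega}\langle X,N\rangle=8H\operatorname{Vol}(\Omega)$.
\end{proof}

After rescaling the metric, \emph{we assume from now on that $H=1$ and $0<\tau\leq2$.}

\subsection{The center map}
For $N=(N_h,\nu)\in\mathbb S^2$, let
\[\Phi(N)=\frac{N_h}{1+i\tau\nu},\qquad z(\nu)=\int_0^\nu\frac{(1+\tau^2)\,dr}{(1+\tau^2r^2)^2}.\]
Since $d|\Phi|^2=-2\nu\,dz$, the surface $N\mapsto(\Phi(N),z(\nu))$ has normal $N$. On it, $N_h=(1+i\tau\nu)\zeta$ has planar divergence $2$. So this is the rotational sphere with $H=1$. Let $A_N$ be its shape operator at the point with normal $N$.

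\begin{lemma}\label{lem:center}
On a surface $\Sigma$ with $H=1$, the map $c=\zeta-\Phi(N)$ satisfies $c^*\A=-q\,\A$, where
\[q=-\frac{1+\tau^2}{(1+\tau^2\nu^2)^2}\det(A-A_N)\geq0.\]
If $\Sigma$ is compact and connected and $q\equiv0$, then $\Sigma$ is a rotational sphere.
\end{lemma}

\begin{proof}
The differential of $N:\Sigma\to\mathbb S^2$ equals $A$ plus a term depending only on $N$. Since $c$ is constant on the sphere, $dc=-d\Phi\circ(A-A_N)$. The Jacobian of $\Phi$ is $\nu(1+\tau^2)(1+\tau^2\nu^2)^{-2}$, which gives the formula. The operator $A-A_N$ is symmetric and traceless, so $q\geq0$.

If $q\equiv0$, then $A=A_N$. Hence $N:\Sigma\to\mathbb S^2$ is a covering, so a diffeomorphism, and $c$ is constant. After a left translation we have $\zeta=\Phi(N)$, and orthogonality to $N$ determines the coordinate $z$ up to a constant.
\end{proof}

The $(2,0)$-part of $A-A_N$ is a constant multiple of the Abresch--Rosenberg differential, though we will not need this fact. In $\R^3$, the analogue of $c$ is the projection of Bonnet's parallel surface.

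\section{The calibrating field}\label{sec:field}

\subsection{Definition and first estimates}
We introduce some functions of $(t,\nu)\in(0,t_*)\times[-1,1]$, where $t_*=\frac{3}{2\tau^2}\log(1+\tau^2)$. Dots denote $\partial_t$, primes denote $\partial_\nu$, and $s=\sqrt{1-\nu^2}$. Let
\[\nu_t=\tau^{-1}(e^{2\tau^2t}-1)^{1/2}.\]
The set $|\nu|\leq\nu_t$ will be called the \emph{band}, and the sets $\pm\nu>\nu_t$ the \emph{caps}. In the band, let $\rho\in(0,1]$ be the unique solution of
\begin{equation}\label{eq:rho}
\frac{1+\tau^2\nu^2\rho^2}{(1+\tau^2\rho^2)^3}=\frac{e^{2\tau^2t}}{(1+\tau^2)^3},
\end{equation}
and put
\begin{gather*}
k=\tau^2\nu^2\rho^2,\qquad\sigma=\sqrt{1+k},\qquad\Delta=3-\nu^2+2k,\qquad U=1+\tau^2\rho^2,\\
n=\frac{U}{\rho\Delta},\qquad f=\frac{\rho U}{\Delta},\qquad j=\frac{s^2}{\Delta}.
\end{gather*}
Note that $\rho=1$ at $|\nu|=\nu_t$, that $\rho\to0$ as $t\to t_*$, and that $j\leq\frac13$. Differentiating \eqref{eq:rho}, and using $\nu^2U=\nu^2+k$, we get
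\begin{equation}\label{eq:der}
\begin{gathered}
\dot\rho=-(1+k)n,\qquad\rho'=\nu f,\\
\frac{\nu\rho'}{\rho}=\frac{\nu^2+k}{\Delta},\qquad\frac{\nu U'}{U}=\frac{2k}{\Delta},\qquad\frac{\nu\sigma'}{\sigma}=\frac{3k}{\Delta},\qquad\nu k'=\frac{6k(1+k)}{\Delta}\geq2k.
\end{gathered}
\end{equation}
In the caps we set $\rho=1$, $n=f=0$, $k=\tau^2\nu^2$ and $U=(1+\tau^2)|\nu|/\nu_t$. Finally, for all $\nu$, define
\begin{align*}
Y&=\int_0^\nu f(t,r)\,dr,&\varphi&=n(t,0)-\nu\int_0^\nu\frac{n(t,r)-n(t,0)}{r^2}\,dr,\\
V&=-2\tau Y,&g&=(3-\nu^2)\rho-2\nu Y.
\end{align*}
The functions $\rho,U,\varphi,g$ are continuous and even in $\nu$, whereas $Y,V$ are continuous and odd. They satisfy
\begin{equation}\label{eq:psi}
\varphi-\nu\varphi'=n,\qquad g-\nu g'=(3+\nu^2)\rho-\nu^2s^2f.
\end{equation}
In each cap, $\varphi/\nu$, $U/\nu$ and $Y$ depend only on $t$.

The function $\varphi$ will be the speed of the flow, and the field will be
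\begin{equation}\label{eq:W}
W(t,N)=\left(\frac{U+iV}{\varphi}N_h,\ \frac{g\varphi-Us^2}{\nu\varphi}\right),\qquad\text{so that }\langle W,N\rangle=g.
\end{equation}

\begin{lemma}\label{lem:bounds}
In the band, for $\nu>0$,
\begin{equation}\label{eq:bounds}
\nu s^2f\leq Y\leq\frac{\nu\rho U}{3\sigma},\qquad\frac{U}{3\rho}\leq\varphi\leq\frac{\sigma U}{3\rho}.
\end{equation}
Moreover, $W$ is continuous and bounded on $(0,t_*)\times\mathbb S^2$, and $g\to3-\nu^2$ uniformly as $t\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:der} we have $\nu(\log\nu f)'\leq1+3\nu^2/\Delta$. Hence
\[(\nu s^2f)'\leq f\,(s^2+3\nu^2j-2\nu^2)\leq f,\qquad\Big(\frac{\nu\rho U}{3\sigma}\Big)'=\frac{3+2k}{3\sigma}f\geq f,\]
which gives the bounds for $Y$. Next, $(\varphi/\nu)'=-n/\nu^2$, while
\[\Big(\frac{U}{3\rho\nu}\Big)'=-\frac{3+k}{3}\,\frac{n}{\nu^2},\qquad\Big(\frac{\sigma U}{3\rho\nu}\Big)'=-\frac{\sigma(3-2k)}{3}\,\frac{n}{\nu^2},\]
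and $\sigma(3-2k)\leq3$. These three functions are all $n(t,0)/\nu+O(\nu)$ at $\nu=0$, so the bounds for $\varphi$ follow.

Consequently $3\rho/\sqrt{1+k}\leq U/\varphi\leq3\rho$. This also holds in the caps, where $U/\varphi$ does not depend on $\nu$. Since $Y$ is bounded and $U\geq1$, the horizontal part of $W$ is bounded. Since $k\leq4\nu^2$, the vertical part $W_3$ satisfies $2\rho\nu\leq W_3+2Y\leq8\rho\nu$ for $\nu>0$. The last assertion holds because $\nu_t\to0$, $\rho\to1$ and $Y\to0$ as $t\to0$.
\end{proof}

For $|\nu|<1$, let $\eta=\nu/s\in\R$, and regard $\Lambda=\varphi/s$ as a function of $\eta$. Then
\begin{equation}\label{eq:Lambda}
\Lambda-\eta\Lambda_\eta=ns,\qquad\Lambda_\eta=\frac{\varphi-ns^2}{\nu}.
\end{equation}
In the band, \eqref{eq:der} gives $\nu n'/n=(\nu^2+k-2\nu k')/\Delta\leq\nu^2/s^2$. So $ns$ is non-increasing for $\nu>0$, including its drop to zero at $\nu_t$. It follows that $\Lambda$ is convex and even. As $ns\geq0$, the $1$-homogeneous extension of $N\mapsto\varphi(t,\nu)$ is convex. It is thus the support function of the symmetric convex body
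\[Z_t=\{v\in\C\times\R:\langle v,N\rangle\leq\varphi(t,\nu)\text{ for all }N\in\mathbb S^2\},\]
which has $0$ in its interior. If $|\nu|\neq\nu_t$, the unique point of $Z_t$ with outer normal $N$ is $(nN_h,\Lambda_\eta)$. By \eqref{eq:bounds}, the diameter of $Z_t$ is $O(t^{-1/2}+(t_*-t)^{-1/2})$, so it is integrable in $t$.

\subsection{Monotonicity}

\begin{proposition}\label{prop:monotone}
Fix $t\in(0,t_*)$ and let $N_1\neq N_2$ be unit vectors. If $W_i=W(t,N_i)$ and $P_i=N_i/\varphi(t,\nu_i)$, then
\[\langle W_1-W_2,P_1-P_2\rangle>0.\]
\end{proposition}

\begin{proof}
Suppose first that neither vector is vertical, and that $\eta_1\leq\eta_2$. Write $[\,\cdot\,]$ for the value at $\eta_2$ minus the value at $\eta_1$. All integrals are over $[\eta_1,\eta_2]$ with respect to $d\eta$.

\emph{Step 1: reduction to one variable.} Let $\hat g=g/s$, and let $B$ be $\Lambda$ times the vertical part of $W$, so that $U=\Lambda\hat g-\eta B$. If $e_i=(N_i)_h/s_i$, then
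\begin{align*}
\Lambda_1\Lambda_2\langle W_1-W_2,P_1-P_2\rangle={}&\hat g_1\Lambda_2+\hat g_2\Lambda_1-B_1\eta_2-B_2\eta_1\\
&-\re\big((U_1+U_2-i[V])e_1\bar e_2\big).
\end{align*}
If $\eta_1=\eta_2$, this is $2U_1(1-\re(e_1\bar e_2))>0$. Otherwise we bound the real part by $U_1+U_2+[V]^2/(2(U_1+U_2))$, and the expression is at least
\begin{equation}\label{eq:D}
D=[\eta][B]-[\hat g][\Lambda]-\frac{[V]^2}{2(U_1+U_2)}.
\end{equation}

Let $m=B_\eta-\Lambda_\eta\hat g_\eta$. From $B=(\Lambda\hat g-U)/\eta$ and $\eta\partial_\eta=\nu s^2\partial_\nu$ we get
\[\eta^2m=U-\nu s^2U'-s^2n\,(g-\nu g').\]
Using \eqref{eq:der} and \eqref{eq:psi}, we find
\[m=s^2U\big((1-j)^2+\tau^2\rho^2j^2\big)\ \text{ in the band},\qquad m=s^2U\ \text{ in the caps}.\]
On the other hand, $V_\eta^2=4\tau^2\rho^2j^2s^2U^2$ in the band, and $V_\eta=0$ in the caps.

The function $U$ increases with $|\nu|$. By \eqref{eq:rho}, $U^3=(1+k)U(t,0)^3\leq5\,U(t,0)^3$ in the band. So at any point of the band between $\eta_1$ and $\eta_2$ we have $U\leq\max U_i$ and $U\leq3\min U_i$, whence $U_1+U_2\geq\frac43U$. By the Cauchy--Schwarz inequality and $\tau^2\rho^2\leq4$,
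\begin{equation}\label{eq:D2}
D\geq[\eta]\int(m_0+\Lambda_\eta\hat g_\eta)-[\hat g][\Lambda],
\end{equation}
where $m_0=s^2U((1-j)^2-2j^2)$ in the band and $m_0=s^2U$ in the caps.

\emph{Step 2: correcting the non-convexity of $\hat g$.} By \eqref{eq:psi},
\[\hat g_\eta=\rho\nu(1+\nu^2)-2Y+\nu s^4f.\]
Let $h=s^2(\frac95Y-\nu s^2f)$. This function is odd, and it is non-negative for $\nu\geq0$ by \eqref{eq:bounds}. We claim that the continuous odd function
\[\hat g_\eta+h=\rho\nu(1+\nu^2)-\tfrac15(1+9\nu^2)Y\]
is increasing. With $x=\nu^2$ and $\nu>0$, its derivative in $\nu$ is
\[\rho(1+3x)-\tfrac15(1-x)(1+5x)f-\tfrac{18}5\nu Y.\]
In the band, $U/\Delta$ and $U/\sigma$ increase with $\tau^2\rho^2\leq4$ for fixed $\nu$. Therefore
\begin{equation}\label{eq:fY}
f\leq\frac{5\rho}{3+7x},\qquad Y\leq\frac{5\rho\nu}{3\sqrt{1+4x}},
\end{equation}
and these bounds persist in the upper cap. Now
\[\frac{(1-x)(1+5x)}{3+7x}<\frac25,\qquad\frac{6x}{\sqrt{1+4x}}\leq\frac35+3x.\]
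The first inequality is $25x^2-6x+1>0$. The second follows from $(1+5x)^2\geq20x$ and $1+4x\geq5x$. This proves the claim.

Since $\Lambda_\eta$ is also non-decreasing, Chebyshev's integral inequality gives
\[[\eta]\int\Lambda_\eta(\hat g_\eta+h)\geq[\Lambda]\Big([\hat g]+\int h\Big)\geq[\Lambda][\hat g].\]
In the last step we used that $\Lambda$ and a primitive of $h$ are both even and non-decreasing in $|\eta|$. Thus \eqref{eq:D2} yields
\begin{equation}\label{eq:D3}
D\geq[\eta]\int(m_0-\Lambda_\eta h).
\end{equation}

\emph{Step 3: the integrand is positive.} Let $0<\nu<1$. In the band, \eqref{eq:bounds} and \eqref{eq:Lambda} give
\[0\leq\Lambda_\eta\leq\frac{U}{\rho\nu}\Big(\frac\sigma3-j\Big),\qquad0\leq h\leq s^2\nu\rho U\Big(\frac{3}{5\sigma}-j\Big).\]
As $\frac\sigma3+\frac3{5\sigma}\geq\frac2{\sqrt5}$ and $U\leq5$, we obtain $\Lambda_\eta h\leq s^2U(1-\sqrt5j)^2$. Hence
\[m_0-\Lambda_\eta h\geq s^2Uj\,(2\sqrt5-2-6j)>0.\]
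In the cap, $\Lambda_\eta=\varphi/\nu$ and $Y$ keep their values at $\nu_t$. By \eqref{eq:bounds},
\[\Lambda_\eta h\leq\tfrac15s^2U(t,\nu_t)^2\leq s^2U(t,\nu_t)<m_0.\]
The integrand is even, so $D>0$.

If exactly one $N_i$ is vertical, divide \eqref{eq:D3} by $\Lambda_1\Lambda_2$ and pass to the limit. The inequality remains strict because $|\eta|/\Lambda\to1/\varphi(t,1)>0$. If both are vertical, the product equals $4g/\varphi$ at $\nu=1$, where $g=2(\rho-Y)>0$ by \eqref{eq:fY}.
\end{proof}

\begin{remark}\label{rmk:limit}
The lower bound for $Y$ in \eqref{eq:bounds} holds for every $\tau$. If $\tau\geq6$ and $\nu_t=1/\tau$, it gives $Y(t,1)>1$, so Proposition~\ref{prop:monotone} is false for $N_1=-N_2=\xi$. Small values of $H/\tau$ therefore require more than sharper estimates for this field.
\end{remark}

\section{Curves issuing from an $H$-surface}\label{sec:curves}

\subsection{Characteristics}
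Let $\Sigma$ be a surface with $H=1$, and let $x\in\Sigma$ have normal $(N_h,\nu)$. The \emph{characteristic} from $x$ is the curve $t\mapsto F(x,t)$, $t\in[0,t_*]$, with $F(x,0)=x$ and the following velocity. Transport $N(x)$ along the curve to a vector $N^t=(w,\nu)$ by keeping \eqref{eq:momentum} constant, and let $-\dot F$ be the point of $Z_t$ with normal $N^t$. Explicitly,
\[\dot F=-(nw,\Lambda_\eta),\qquad\dot w=-2i\tau\nu n\,w.\]
In particular, $N^t$ is a unit vector and $\langle N^t,\dot F\rangle=-\varphi$. A characteristic is determined by its position and by $N^t$ at any given time. It is vertical as long as $\nu$ belongs to a cap.

Let $\beta=\arctan(\tau\nu\rho)$ and $\beta_0=\arctan(\tau\nu)$. By \eqref{eq:der}, $\dot\beta=-\tau\nu n$. Thus, for $\nu\neq0$,
\begin{equation}\label{eq:explicit}
w=e^{2i(\beta-\beta_0)}N_h,\qquad\zeta\circ F=o+\frac{w}{2i\tau\nu},\qquad o=\zeta(x)-\frac{N_h}{2i\tau\nu}.
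\end{equation}
As $t\to t_*$, we have $\beta\to0$, and $\zeta\circ F$ tends to the center map $c$. The convergence is $\mathcal C^1$ on compact subsets of $\{\nu\neq0\}$. Define $J(x,t)$ on this set by
\[F(\cdot,t)^*\A=J\,\A|_\Sigma.\]
Then $J=1$ in the caps. By Lemma~\ref{lem:center}, $J\to-q$ locally uniformly as $t\to t_*$.

\subsection{The divergence formula}

\begin{proposition}\label{prop:div}
Consider an open subset of $\Sigma\times(0,t_*)$ on which $0<|\nu|<1$, $|\nu|\neq\nu_t$, the map $F$ is a diffeomorphism onto its image, and $\langle N^t,dF\rangle=-\varphi\,dt$. Then $F^*\vol=-\varphi J\,dt\wedge dA$, and the field $W(t,N^t)$ on the image satisfies
\[\dv W=8+\frac{(1+k)\,n\,(5-\nu^2-4\rho)}{\varphi}\,\frac qJ.\]
\end{proposition}

\begin{proof}
\emph{Step 1: forms on $\Sigma$.} For an arbitrary function $\beta$ of $\nu$, define $w_\beta$ and $\zeta_\beta$ by \eqref{eq:explicit}, and set
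\[\bar w_\beta\,d\zeta_\beta=\nu\gamma_\beta+i\alpha_\beta,\qquad\A_\beta=\zeta_\beta^*\A.\]
We use the subscript $0$ for $\beta=\beta_0$, the subscript $*$ for $\beta=0$, and no subscript for $\beta=\beta(t,\cdot)$. Thus $\A_*=-q\A_0$ and $\A=J\A_0$.

With $v=w_\beta/\nu$, we have $\gamma_\beta=\re(\bar v\,d\zeta_\beta)$, and a direct expansion gives
\[2\tau\A_\beta-d\gamma_\beta=2\tau\,o^*\A-\tfrac1{2\tau}v^*\A.\]
The right-hand side does not depend on $\beta$, because $|v|$ is a function of $\nu$. By \eqref{eq:structure}, it follows that
\begin{equation}\label{eq:dgamma}
d\gamma_\beta=2\tau\A_\beta\qquad\text{for all }\beta.
\end{equation}

Write $\equiv$ for equality modulo multiples of $d\nu$ by functions of $\nu$. Such forms are killed by both $d$ and $d\nu\wedge\cdot$. Let
\[\Xi=\bar w_*\,do,\qquad\chi=\frac{s^2}{2\tau\nu^2}\,d(\arg w_*),\qquad\text{so that }d\chi=-\frac{2}{\nu s^2}\,d\nu\wedge\chi.\]
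Then $\bar w_\beta\,d\zeta_\beta\equiv e^{-2i\beta}\Xi+\nu\chi$. Hence, for real functions $x_1,x_2$ of $\nu$,
\begin{equation}\label{eq:rule}
x_1\gamma_\beta+x_2\alpha_\beta\equiv\tfrac1\nu\re\big((x_1-i\nu x_2)e^{-2i\beta}\Xi\big)+x_1\chi.
\end{equation}
Since $(1+i\tau\nu)e^{-2i\beta_0}=1-i\tau\nu$, we get $\gamma_0-\tau\alpha_0\equiv\gamma_*+\tau\alpha_*$. The left-hand side is closed by \eqref{eq:structure}, so
\begin{equation}\label{eq:parallel}
d\alpha_*=-2\A_*.
\end{equation}

\emph{Step 2: the divergence as a $2$-form.} Put $G=g/\nu$, $\ell=\varphi/\nu$ and $E=\dot G+8\ell$. The form $F^*\A$ on $\Sigma\times(0,t_*)$ equals $\A-n\,dt\wedge\alpha$. By hypothesis, $F^*\theta=-(\re(\bar w\,F^*d\zeta)+\varphi\,dt)/\nu$. From this and \eqref{eq:W},
\[F^*\vol=-\ell\,dt\wedge\A,\qquad F^*(\iota_W\vol)=G\,F^*\A+dt\wedge\big(\tfrac U\nu\alpha-V\gamma\big).\]
Taking the exterior derivative, we find $\dv W-8=-\mathcal P/(\ell\A)$, where
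\[\mathcal P=E\A+nG'\,d\nu\wedge\alpha-d\big(\tfrac U\nu\alpha-V\gamma\big)\]
is a $2$-form on $\Sigma$ for each $t$. It remains to prove that $\mathcal P=0$ in the caps, and that in the band
\begin{equation}\label{eq:P}
\mathcal P=(2\dot a-\dot b)\A_*,\qquad a=\frac{\rho^2}{\nu},\quad b=\frac{(5-\nu^2)\rho}{\nu}.
\end{equation}
Indeed, $2\dot a-\dot b=(1+k)n(5-\nu^2-4\rho)/\nu$.

\emph{Step 3: the band.} Here $e^{2i\beta}=(1+i\tau\nu\rho)/(1-i\tau\nu\rho)$. From $\rho'=\nu f$ one checks that $G'=b'-2a'/\rho$ and $b'-(1-k)a'/\rho=-4\rho/\nu^2$. These two identities say that
\[b'-2i\tau\nu a'=e^{-2i\beta}\Big(-G'-\frac{4i}{\tau\nu^3}\Big)+\frac{4i}{\tau\nu^3}.\]
Differentiating in $t$, with $\dot\beta=-\tau\nu n$ and $\ell'=-n/\nu^2$, we obtain
\begin{equation}\label{eq:I}
\dot b'-2i\tau\nu\dot a'=-e^{-2i\beta}(E'+2i\tau\nu nG').
\end{equation}
Next, $\dot\rho=-(1+k)n$ gives
\begin{equation}\label{eq:II}
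(C+iU)e^{-2i\beta}=i\nu\dot a-\frac{\dot b}{2\tau},\qquad C:=\frac{n\,(8k+(1-k)(5-\nu^2))}{2\tau\nu}.
\end{equation}
Differentiate \eqref{eq:II} in $\nu$, substitute \eqref{eq:I}, multiply by $e^{2i\beta}$ and take real parts. As $\beta'=3\tau\rho/\Delta$, the result is
\[\Big(C-\frac E{2\tau}\Big)'=-2\beta'U-\dot a\sin2\beta=-6\tau f+4\tau f=V'.\]
Both $C-E/(2\tau)$ and $V$ are odd and meromorphic at $\nu=0$, so
\begin{equation}\label{eq:III}
2\tau C=E+2\tau V.
\end{equation}
Now \eqref{eq:dgamma}, \eqref{eq:parallel} and \eqref{eq:III} give
\begin{align*}
\mathcal P-(2\dot a-\dot b)\A_*={}&d\Big(C\gamma-\frac U\nu\alpha+\frac{\dot b}{2\tau}\gamma_*+\dot a\alpha_*\Big)\\
&-d\nu\wedge\Big(\frac{E'}{2\tau}\gamma-nG'\alpha+\frac{\dot b'}{2\tau}\gamma_*+\dot a'\alpha_*\Big).
\end{align*}
Apply \eqref{eq:rule} to both brackets. The terms in $\Xi$ cancel, by \eqref{eq:II} in the first and by \eqref{eq:I} in the second. With $\Pi=2\tau C+\dot b=-2nks^2/\nu$, what remains is
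\[\frac1{2\tau}\Big(\Pi'-\frac{2\Pi}{\nu s^2}-E'-\dot b'\Big)d\nu\wedge\chi=\Big(V'-\frac{\Pi}{\tau\nu s^2}\Big)d\nu\wedge\chi=0.\]
This proves \eqref{eq:P}.

\emph{Step 4: the caps.} Here $\beta=\beta_0$, $n=0$, and $E$, $U/\nu$, $V$ depend only on $t$. By \eqref{eq:structure}, $\mathcal P=(E+2\tau V-2U/\nu)\A_0$. We evaluate the coefficient at $\nu=\nu_t$, the other cap being symmetric. In what follows, $n$ and $f$ take their values on the side of the band.

The function $G$ is continuous, and $G'$ jumps by $-s^2f$ on passing from the band to the cap. Since $\dot\nu_t=-\dot\rho/\rho'=(1+k)n/(\nu f)$, the function $\dot G$ jumps by $s^2(1+k)n/\nu$. So, by \eqref{eq:III}, in the cap
\[E+2\tau V=\frac n\nu\big(8k+(1-k)(5-\nu^2)+s^2(1+k)\big)=\frac{2n\Delta}{\nu}=\frac{2U}{\nu}.\]
Hence $\mathcal P=0$.
\end{proof}

\section{Uniqueness results}\label{sec:uniqueness}

Let $\Omega$ and $\Sigma$ be as in Theorem~\ref{thm:ineq}, with $H=1$. The surface $\Sigma$ is real analytic. By Lemma~\ref{lem:center}, we may assume that $q\not\equiv0$. Also $\nu$ is not constant, since $\int_\Sigma\nu=0$ and $\nu\not\equiv0$. Therefore the zero set of $q$ and the level sets of $\nu$ have dimension at most $1$.

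We enlarge $\Omega$ by a collar, and let $d_\Sigma$ be the signed distance to $\Sigma$, positive outside $\Omega$. All left translations below are small. They are applied to curves after developing them in $\Nil(\tau)$.

\subsection{The arrival time}
An absolutely continuous curve $\delta:[0,t]\to\Omega$ is \emph{admissible} if $\delta(0)\in\Sigma$ and $-\dot\delta(r)\in Z_r$ for almost all $r$. Admissible curves may rest, since $0\in Z_r$. For $y\in\Omega$, let $u(y)$ be the least time at which an admissible curve reaches $y$. Put $u(y)=t_*$ if none does before $t_*$.

The bodies $Z_r$ are convex and have integrable diameter. So the least time is attained, by curves that we call \emph{minimizing}, and $u$ is lower semicontinuous. The bodies also contain balls around $0$, locally uniformly in $r$. So $u$ is locally Lipschitz on $\{0<u<t_*\}$, which is open, and $u\to0$ at $\Sigma$.

\begin{lemma}\label{lem:support}
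Let $0<t=u(y)<t_*$. Every minimizing curve for $y$ is a characteristic, and its vector $P=N^t/\varphi$ at $y$ satisfies
\[u(y')\leq t-\langle P,y'-y\rangle+o(|y'-y|)\qquad\text{as }y'\to y.\]
\end{lemma}

\begin{proof}
Consider curves $\delta$ on $[0,t]$ with $-\dot\delta\in Z_r$ and $\delta(t)=y$. None of them has $d_\Sigma(\delta(0))>0$. Otherwise, for small $\varepsilon>0$, the left translate of $\delta|_{[0,t-\varepsilon]}$ ending at $y$ would still start outside $\Omega$. Resting at its last point on $\Sigma$ and then following it, we would reach $y$ at time $t-\varepsilon$.

Thus a minimizing curve $\delta$ maximizes $d_\Sigma(\delta(0))$, and we apply the argument of Pontryagin's principle. Changing the velocity on a short interval around $r$ moves the earlier part of the curve by a left translation. The first-order effect on $d_\Sigma(\delta(0))$ is therefore measured by the vector $N^r$ obtained from $N(\delta(0))$ by keeping \eqref{eq:momentum} constant. Hence $-\dot\delta(r)$ maximizes $\langle N^r,\cdot\rangle$ on $Z_r$ for almost all $r$. By rotational symmetry, the horizontal parts of $\dot\delta$ and $N^r$ are parallel, so $|N^r|=1$. Since $|\nu|=\nu_r$ for at most one $r$, the curve is a characteristic.

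Continue it slightly beyond $t$. For $(y',t')$ close to $(y,t)$, translate $\delta|_{[0,t']}$ so that it ends at $y'$. By the conservation of \eqref{eq:momentum}, its initial point $x'$ satisfies
\[d_\Sigma(x')=\langle N^t,y'-y\rangle+\varphi\,(t'-t)+o(|y'-y|+|t'-t|).\]
Whenever $d_\Sigma(x')\geq0$ we have $u(y')\leq t'$, and the inequality follows.
\end{proof}

Where $u$ is differentiable, it follows that $\nabla u=-P$. There the minimizing curve is unique, and we call its initial point $x(y)$.

To handle the cut locus, we use the following standard facts.
\begin{itemize}
\item[a)] Absolutely convergent iterated parameter integrals of globally subanalytic functions are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$, see~\cite{CLR,CM}.
\item[b)] A bounded definable map on a bounded definable domain in $\R^3$ is $\mathcal C^2$ outside finitely many smooth cells of dimension at most $2$. Outside a set of dimension at most $1$, it extends continuously to each $2$-cell, or \emph{wall}, from either side. Definable maps do not raise dimension. See~\cite{DM}.
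\item[c)] Such a map has a uniformly bounded number of intervals of monotonicity on coordinate lines, so it has bounded variation. The Gauss--Green formula therefore holds for it, with jump terms on the walls~\cite[Chapter 3]{AFP}.
\end{itemize}
By (a), all functions of Section~\ref{sec:field} and the characteristics are definable, as we work in finitely many analytic charts. By Lemma~\ref{lem:support}, so are $u$ and $x(y)$.

Consequently, after removing a definable set of dimension at most $2$ from $\{0<u<t_*\}$, we obtain an open set $\mathcal R$ of \emph{regular points} with the following properties. The map $y\mapsto(x(y),u(y))$ is smooth on $\mathcal R$ and is a local inverse of $F$. Along its image, $q>0$, $0<|\nu|<1$ and $|\nu|\neq\nu_t$. Since $\nabla u=-N^t/\varphi$, Proposition~\ref{prop:div} applies on $\mathcal R$.

\begin{lemma}\label{lem:J}
We have $J(x(y),u(y))>0$ for all $y\in\mathcal R$. Moreover, the set $K=\{u=t_*\}$ has dimension at most $1$.
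\end{lemma}

\begin{proof}
Let $O\subset\mathcal R$ be a small ball. The set $\widehat O=\{(x(y),r):y\in O,\ 0<r<u(y)\}$ is open and connected, and it contains $(x(y),u(y))$ for all $y\in O$.

We claim that $F$ is injective on $\widehat O$. Suppose that $F(x_1,r_1)=F(x_2,r_2)$ with $r_2\leq r_1$ and $x_1=x(y_1)$. Follow the characteristic from $x_2$ until $r_2$, rest until $r_1$, and then follow the characteristic from $x_1$ up to $y_1$. This is a minimizing curve for $y_1$. By uniqueness, $x_2=x_1$ and $r_2=r_1$.

Being continuous and injective, $F$ has the same orientation throughout $\widehat O$. For small $r$ it is a flow by vertical translations, with $J=1$. The formula for $F^*\vol$ in Proposition~\ref{prop:div} then gives $J>0$ on $O$.

Now let $y\in\partial K$, and take regular points $y_i\to y$. By lower semicontinuity, $u(y_i)\to t_*$. We may assume that $x(y_i)\to x$, so that $y=F(x,t_*)$. If $\nu(x)\neq0$, then $J(x(y_i),u(y_i))\to-q(x)$, which forces $q(x)=0$. Thus $\partial K\subset F(\{\nu q=0\}\times\{t_*\})$ has dimension at most $1$. Such a set does not disconnect $\Omega$, so $K=\partial K$.
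\end{proof}

\subsection{Proof of Theorems~\ref{thm:ineq} and~\ref{thm:main}}
Consider the field
\[W(y)=W\big(u(y),-\nabla u/|\nabla u|\big).\]
It is bounded, definable, and defined outside a set of dimension at most $2$. As $y\to x\in\Sigma$, we have $u(y)\to0$ and $N^t\to N(x)$. So its outer normal trace on $\Sigma$ is $3-\nu^2$, by Lemma~\ref{lem:bounds}. For each wall, choose a unit normal $\mathbf n$ and mark with $+$ the side into which it points. The Gauss--Green formula reads
\begin{equation}\label{eq:GG}
\int_\Sigma(3-\nu^2)-8\operatorname{Vol}(\Omega)=\int_{\mathcal R}(\dv W-8)+\int_{\text{walls}}\langle W^+-W^-,\mathbf n\rangle.
\end{equation}

By Proposition~\ref{prop:div} and Lemma~\ref{lem:J}, the first integrand is non-negative. It is positive at regular points where $\nu$ lies in the band.

At a generic point $y$ of a wall, $u$ is continuous and is $\mathcal C^1$ up to the wall from each side, with gradients $-P^\pm$. Hence $P^+-P^-=\lambda\mathbf n$ for some $\lambda\in\R$. Limits of minimizing curves are minimizing, so Lemma~\ref{lem:support} applies to $P^-$. Taking $y'=y+\varepsilon\mathbf n$ there, we get $\lambda\geq0$. If $\lambda=0$, then $W^+=W^-$. If $\lambda>0$, Proposition~\ref{prop:monotone} gives
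\[\langle W^+-W^-,\mathbf n\rangle=\lambda^{-1}\langle W^+-W^-,P^+-P^-\rangle>0.\]
So the second integrand is also non-negative.

It remains to see that \eqref{eq:GG} is not zero. This is clear if some regular point lies in the band. Otherwise $|\nu|>\nu_{u(y)}$ at every $y\in\mathcal R$. Both signs of $\nu$ occur in $\mathcal R$, because they occur on $\Sigma$. Since $\Omega$ is connected, some wall has $\nu>0$ on one side and $\nu<0$ on the other. Along it $P^+\neq P^-$, so its contribution is positive. This proves \eqref{eq:ineq}, and with it Theorem~\ref{thm:ineq}.

Finally, let $\Sigma$ be as in Theorem~\ref{thm:main}. Then $\nu\neq0$ at a maximum of $z$ on $\Sigma$. By Lemma~\ref{lem:mink}, inequality \eqref{eq:ineq} does not hold. Therefore $\Sigma$ is a rotational sphere. \qed

\end{document}
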